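\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\vp}{\varepsilon}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\ba}{\mathbf a}
\newcommand{\bx}{\mathbf x}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\begin{document}

\title{Stable slices with non-empty interior and blenders for non-invertible holomorphic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Lambda$ be a saddle basic set, free of critical points, for a holomorphic map $f$ of $\mathbb P^2$, and let $\phi^s=\log|Df|_{E^s}|$. If the pressure $P(2\phi^s)$ is negative, the stable slices $W^s_r(q)\cap\Lambda$ have dimension less than 2. We prove that beyond this threshold they contain discs. Suppose that $P(2\phi^s)>0$, that different prehistories of a point have different unstable manifolds, and that one periodic point has multipliers with non-real ratio. Then every stable slice has dense interior, and $\Lambda$ is a blender. Theorem \ref{main} also allows unstable manifolds to coincide, provided the entropy of the coincidences is less than the pressure. No perturbation is made and no transversality is assumed, so the result applies to individual polynomial maps. For the family $(z^2,w^2+\lambda w+\vp z)$, with $\lambda$ non-real and $\vp\neq0$ small, it gives the threshold $|\lambda|=1/\sqrt2$. The proof rests on a pointwise estimate of Dolgopyat type, which produces measures with H\"older densities on all the slices of a horseshoe. The last section treats real surfaces. There we also show that an analytic fat solenoidal attractor is either a graph or has a H\"older continuous SRB density.
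\end{abstract}

\noindent{\bf Keywords:} stable slices, basic sets, non-invertible maps, blenders, folding entropy.

\bigskip

\noindent \S1. Introduction and notations. Systems of branches.

\noindent \S2. H\"older densities on vertical curves, by a pointwise estimate.

\noindent \S3. Dependence of the unstable direction on the prehistory.

\noindent \S4. Interior of the stable slices in the holomorphic case.

\noindent \S5. Results in the real case.

\section{Introduction and notations. Systems of branches}

For basic sets of surface diffeomorphisms \cite{MM} and of complex H\'enon maps \cite{VW}, the dimension of a stable slice is the zero of $t\mapsto P(t\phi^s)$. For a non-invertible map, a slice is a union of images of other slices, and these images may overlap. The zero of the pressure is then only an upper bound \cite{Mi}. Mihailescu and Urba\'nski improved this bound by counting preimages \cite{MU1} and by means of the inverse pressure \cite{MU2}. In \cite{MU} they obtained lower estimates, and an exact formula when $f|_\Lambda$ is open.

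Overlaps are forced when the zero of the pressure exceeds the real dimension of the stable manifolds. One then expects the slices to fill open sets. The robust form of this property goes back to Bonatti and D\'iaz \cite{BD}. A basic set is a \emph{blender} if some non-empty open set is covered by the local unstable manifolds of its continuation, for all nearby maps. Berger conjectured that, for real maps, sufficiently large entropy gives a blender outside an exceptional set of maps of infinite codimension; see \cite[Conjecture A]{Bi}.

The earlier results on this question either perturb the map or stay far from the threshold. Transversality methods give positive measure for almost all parameters \cite{MU3}, \cite{Bi}. Moreira and Silva \cite{MS} create blenders by perturbing horseshoes. In $\mathbb P^2$, Dujardin \cite{Du} and Taflin \cite{Ta} construct blenders through explicit coverings, which use a multiplier close to the unit circle. We give here a criterion which holds down to the threshold and concerns the given map itself.

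Let $f$ be a holomorphic map of $\mathbb P^2$; any complex surface would do. By a \emph{saddle basic set} we mean a compact, transitive, locally maximal hyperbolic set $\Lambda=f(\Lambda)$, with one stable and one unstable direction, which contains no critical point. We write $\hat\Lambda$ for the space of prehistories $\hat q=(q,q_{-1},\dots)$ in $\Lambda$. The local unstable manifold depends on $\hat q$, and the local stable disc $W^s_r(q)$ only on $q$; see \cite{Ru}, \cite{MU}.

Consider a set of prehistories of one point $q$ whose unstable manifolds all have the same germ at $q$. Let $\omega_n$ be the largest number of distinct points $q_{-n}$ that can occur in such a set. The sequence $\omega_n$ is submultiplicative, and we put
$$h_{ov}:=\lim_n \tfrac1n\log\omega_n .$$
If different prehistories of a point always have different germs, then $h_{ov}=0$.

\begin{thm}\label{main}
Let $\Lambda$ be a saddle basic set of a holomorphic map $f$. Assume that
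\begin{itemize}
\item[(i)] the ratio of the two multipliers of some periodic point of $\Lambda$ is not real;
\item[(ii)] $P(2\phi^s)>h_{ov}$.
\end{itemize}
Then for every $q\in\Lambda$ the interior of $W^s_r(q)\cap\Lambda$ in $W^s_r(q)$ is dense in $W^s_r(q)\cap\Lambda$. The same is true for the continuation of $\Lambda$ under all holomorphic maps close to $f$, and $\Lambda$ is a blender.
\end{thm}

In particular the stable dimension equals 2 at every point, for all nearby maps. If $P(2\phi^s)<0$, it is less than 2 everywhere by \cite{Mi}. So when $h_{ov}=0$ and (i) holds, the sign of the pressure decides whether the slices have interior; we do not treat the case $P(2\phi^s)=0$. The term $h_{ov}$ cannot be omitted, as basic sets inside an invariant complex curve show. Some condition like (i) is needed too, because the slices of a basic set in an invariant totally real surface lie in real curves.

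The real counterpart, Theorem \ref{real}, needs no condition (i). The most studied real example is Tsujii's attractor for $(x,y)\mapsto(\ell x,\lambda y+\Psi(x))$ with $\ell\lambda>1$. Its SRB measure is absolutely continuous for generic $\Psi$ \cite{Ts}. Avila, Gou\"ezel and Tsujii \cite{AGT} obtain a continuous density and non-empty interior for generic $\Psi$ when $\ell\lambda^3>1$. They also report a generic result on the interior announced by Bam\'on, Kiwi and Rivera-Letelier; see \cite{BKRU} for $\lambda$ near 1. For analytic $\Psi$, Ren \cite{Re} proved that the measure has dimension 2 unless the attractor is a graph. Leclerc and Ren \cite{LR} ask whether absolute continuity holds for all area-expanding analytic skew products whose attractor is not a graph. For Tsujii's family, Theorem \ref{srb} gives a H\"older density.

The central step is Theorem \ref{dens}. We estimate a Littlewood--Paley piece of a slice measure at a single point, by expanding it over the tree of preimages of that point. If there is no cancellation, the contributions of different branches must be nearly proportional. We compare two nearby preimages, each lying on unstable manifolds of several slopes. This makes a function with spectrum in an annulus nearly invariant under short translations, which is impossible.

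The use of a majorant, and of non-integrability to force cancellation, follows Dolgopyat \cite{Do}. The hypothesis of Theorem \ref{dens} is a variant of Tsujii's transversality condition \cite{Ts}. We verify it in \S3, using entropy computations in the manner of \cite{LY}, \cite{FH} and an interpolation argument for jets.

\medskip

We now fix the model used in the proofs. Let $\K$ be $\mathbb R$ or $\mathbb C$, and $d=\dim_{\mathbb R}\K$. Let $\D$ be the closed unit disc of $\K$, and $R=\D\times\D$, with coordinates $(z,y)$. A \emph{horizontal curve} is a $C^1$ graph $y=\gamma(z)$ in $R$ with $|\gamma'|\le\frac12$. A \emph{vertical curve} is a graph $z=\psi(y)$ of the same kind. When $\K=\mathbb C$, curves and maps are holomorphic. A \emph{hyperplane} of $\K$ is a point if $d=1$ and a real affine line if $d=2$.

\begin{defn}
A \emph{system} is a finite family of diffeomorphisms $f_a:R_a\to R^a$, $a\in\A$, between compact subsets of $R$, with $R_a\subset \operatorname{int}\D\times\D$. They extend to $C^{1,1}$ diffeomorphisms between neighbourhoods and satisfy the following conditions.
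\begin{itemize}
\item For every horizontal curve $\gamma$, the set $f_a(\gamma\cap R_a)$ is a horizontal curve. On it, $f_a^{-1}$ has derivative at most $\frac15$ in modulus, in the coordinate $z$.
\item For every vertical curve $W$, the set $W_a:=f_a^{-1}(W\cap R^a)$ is a vertical curve. In the coordinate $y$, $f_a:W_a\to W$ is a map $\varphi^W_a:\D\to\frac12\D$ with $|(\varphi^W_a)'|\le\frac15$.
\end{itemize}
For a word $w=a_1\dots a_n$ put $f_w=f_{a_1}\circ\dots\circ f_{a_n}:R_w\to R^w$, and define $W_w$ and $\varphi_w^W$ accordingly. We also require:
\begin{itemize}
\item[(S)] there are $Q$ and $r_0>0$ such that, for all $n$, each ball of radius $r_0^n$ meets at most $Q$ of the sets $R_w$ with $|w|=n$.
\end{itemize}
\end{defn}

Condition (S) holds if the $R_a$ are disjoint. Nothing is assumed about the overlaps of the $R^a$. The maps $f_w$ with $|w|=n$ form again a system, which we call the $n$-th power. The following facts are the standard consequences of the graph transform and of bounded distortion.

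\smallskip
(A) Let $\mathcal V$ be the set of vertical curves with $\operatorname{Lip}\psi'\le C_0$, where $C_0$ is large. It is $C^1$-compact and is preserved by $W\mapsto W_a$, and $\|W_w-\tilde W_w\|_{C^1}\le C2^{-|w|}$ for $W,\tilde W\in\mathcal V$. For $\ba\in\A^{\mathbb N}$ the strips $R^{a_1\dots a_n}$ shrink to a horizontal curve $\gamma_\ba$. These curves are bounded in $C^{1,1}$, and in every $C^k$ if the branches are $C^\infty$. Let $\pi_W(\ba)$ be the $y$-coordinate of $\gamma_\ba\cap W$. Then $\pi_W(w\ba)=\varphi^W_w(\pi_{W_w}(\ba))$.

\smallskip
(B) Put $\lambda_w=\min|(\varphi_w^W)'(y)|$, the minimum being over $W\in\mathcal V$ and $y\in\D$. Then $\lambda_u\lambda_w\le\lambda_{uw}\le C\lambda_u\lambda_w$, and $\varphi_w^W$ multiplies distances by a factor $\asymp\lambda_w$. Moreover
$$(\varphi^{\tilde W}_w)'(\tilde y)\big/(\varphi_w^W)'(y)=1+O\big(|y-\tilde y|+\|W-\tilde W\|_{C^1}\big).$$
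Similarly, on horizontal curves bounded in $C^{1,1}$, the map $f_w^{-1}$ multiplies distances by a factor $\asymp b_w$, where $b_{uw}\asymp b_ub_w$. Both $\lambda_w$ and $b_w$ lie between $C^{-|w|}$ and $5^{-|w|}$. The Lipschitz constants of $f_w^{-1}$ and $f_w$ are at most $C/\lambda_w$ and $C/b_w$.

\smallskip
(C) At a point of $W$, a direction transverse to $W$ is spanned by a unique vector $(1,0)+c\,(\psi',1)$. We call $c$ its \emph{slope}. Horizontal curves have $|c|\le\frac23$, and $c_W(\ba)$ denotes the slope of $\gamma_\ba$. At a point of $W_w$, the derivative $Df_w$ acts on slopes by an invertible $\K$-affine map, whose linear part has modulus at most $15^{-|w|}$. This affine map is a Lipschitz function of the point, uniformly in $w$ and $W\in\mathcal V$.

\smallskip
Choose weights $p_a>0$ with sum 1. Let $m$ be the Bernoulli measure on $\A^{\mathbb N}$, and put $p_w=m[w]$ and $\mu_W=(\pi_W)_*m$. Let $s\in[0,d]$ be the supremum of the $t$ such that $\mu_W(B(y,r))\le Cr^t$ uniformly in $W\in\mathcal V$, $y$ and $r$. Put $J_w=p_w\lambda_w^{-s}$. Grouping words according to the dyadic size of $\lambda_u$, we get, for every $\vp>0$,
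\begin{equation}\label{frost}
\sum_{|u|=n,\ y\in\varphi_u^W(\D)}J_u\le C_\vp e^{\vp n}.
\end{equation}
For a hyperplane $E$ define
$$\mathcal U_n(W,y,E)=\{u\in\A^n:\ \pi_W(u\ba)=y \text{ and } c_W(u\ba)\in E\text{ for some }\ba\},$$
$$Z_n(t)=\sup_{W,y,E}\ \sum_{u\in\mathcal U_n(W,y,E)}p_u\lambda_u^{-t}.$$
By (B) and (C), the sequence $Z_n(t)$ is submultiplicative.

A \emph{compact family} of systems has a common alphabet, common weights and common constants in (S). It is $C^1$-compact, with uniformly Lipschitz derivatives. For such a family, $s$ and $Z_n$ are defined by taking all the bounds uniformly over the family.

\section{H\"older densities on vertical curves, by a pointwise estimate}

For $K\ge8$ and a function $G$ on $\K$ put
$$\|G\|^2=\int|G(\tau)|^2(1+|\tau|)^{-2K}d\tau,\qquad T_\Delta G=G(\cdot-\Delta).$$
The operator $T_\Delta$ has norm at most $(1+|\Delta|)^K$. Hence convolution with a Schwartz function is a bounded operator. Let $\mathcal B$ be the space of real Schwartz functions with spectrum in $\{1\le|\xi|\le4\}$. Every $G\in\mathcal B$ equals its convolution with a fixed Schwartz function. So $|G(0)|\le C\|G\|$, and $\|T_\Delta G-G\|\le C|\Delta|\,\|G\|$ for $|\Delta|\le1$.

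\begin{lem}\label{band}
Suppose that $|\Delta_1|,\dots,|\Delta_d|\le\frac16$ and that $\max_i|\langle\xi,\Delta_i\rangle|\ge\vp_1|\xi|$ for all $\xi$. Then for all $G\in\mathcal B$ and all real numbers $r_i$,
$$\|G\|\le C(K,\vp_1)\sum_i\|T_{\Delta_i}G-r_iG\|.$$
\end{lem}

\begin{proof}
This is clear if some $|r_i|$ is large, so assume the $r_i$ bounded. Put $m_i(\xi)=e^{-\sqrt{-1}\langle\xi,\Delta_i\rangle}-r_i$. Then $|m_i|\ge|\sin\langle\xi,\Delta_i\rangle|$, so $\sum|m_i|^2$ is bounded below on $\{\frac12\le|\xi|\le5\}$. Take a smooth function $\chi$ supported in this annulus and equal to 1 on $\{1\le|\xi|\le4\}$. The functions $k_i$ with Fourier transforms $\chi\,\overline{m_i}/\sum_j|m_j|^2$ are bounded in the Schwartz space, and $G=\sum k_i*(T_{\Delta_i}G-r_iG)$.
\end{proof}

\begin{thm}\label{dens}
Consider a system with weights, or a compact family of them. If $Z_n(s)<1$ for some $n$, then $s=d$, and the measures $\mu_W$, $W\in\mathcal V$, have densities which are uniformly H\"older continuous.
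\end{thm}

\begin{proof}
Let $g\in\mathcal B$ generate a dyadic Littlewood--Paley decomposition. We shall find $\sigma>0$ such that, for all $W\in\mathcal V$, $y_0\in\K$ and small $\rho$,
\begin{equation}\label{goal}
\Big|\int g\Big(\frac{y_0-\pi_W(\ba)}{\rho}\Big)\,dm(\ba)\Big|\le C\rho^{s+\sigma}.
\end{equation}
This says that the piece of $\mu_W$ at frequency $1/\rho$ is $O(\rho^{s-d+\sigma})$ in the uniform norm. If $s<d$, we may assume $s+\sigma<d$. Summing the pieces and convolving with a non-negative band-limited bump then gives $\mu_W(B(y,\rho))\le C\rho^{s+\sigma}$, against the definition of $s$. So $s=d$, and (\ref{goal}) is then the required H\"older bound.

By submultiplicativity, $Z_n(s)\le Ce^{-\kappa n}$ for some $\kappa>0$. Each word belongs to some set $\mathcal U_n$, hence
\begin{equation}\label{fat}
J_w\le Ce^{-\kappa|w|}.
\end{equation}
The constants $\kappa_1,n_1,\kappa_2,\beta,C_*$ below depend only on the system and on $\kappa$. The other parameters are chosen in the following order, each one in terms of those before it:
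$$\vp,\quad n_0,\quad \vp_0,\quad \eta,\quad K,\quad \delta,\quad n,\quad \sigma .$$
We take $\eta\le\min(\vp,\beta/4)$ and $\eta K\ge d+3$. Finally $\rho$ is small, and $N=\log(1/\rho)$.

\medskip
\noindent\emph{Step 1. The tree of preimages.}
Write $\pi=\pi_W$, and call $\ba$ \emph{near} if $|\pi(\ba)-y_0|\le\rho^{1-\eta}$. If no sequence is near, (\ref{goal}) is trivial. Cut each near sequence at its shortest prefix $l$ with $\lambda_l\le\rho^{1-2\eta}$. These words are the \emph{leaves} of a finite tree, whose \emph{vertices} are their prefixes. We have $\lambda_l\asymp\rho^{1-2\eta}$ and $|l|\asymp N$.

If $w$ is a vertex, then by (B) there is a unique $y_w\in\D$ with $\varphi_w^W(y_w)=y_0$. Let $q_w$ be the point of $W_w$ with this coordinate, and put $D_w=(\varphi_w^W)'(y_w)$. If $wu$ is a vertex, write the action of $Df_u$ on slopes at $q_{wu}$ as $c\mapsto c(w,u)+\theta(w,u)c$. Then $|c(w,u)|\le\frac23$ and
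$$c(w,uv)=c(w,u)+\theta(w,u)\,c(wu,v).$$
If moreover $wu\ba$ is near, (B) and (C) give
\begin{equation}\label{slope}
|\pi_{W_w}(u\ba)-y_w|\le C\rho^\eta,\qquad |c_{W_w}(u\ba)-c(w,u)|\le C(15^{-|u|}+\rho^\eta).
\end{equation}
Summing over the leaves $l$ which extend $w$, define
$$G_w(\tau)=\sum_{l}\int_{[l]}g\Big(\tau+\frac{y_0-\pi}\rho\Big)dm,\qquad M(w)=\int_{[w]}\Big(1+\frac{|y_0-\pi|}\rho\Big)^{-K}dm .$$
Then $G_w\in\mathcal B$. Since $\|T_tg\|\le C(1+|t|)^{-K}$, we have $\|G_w\|\le CM(w)$. The integral in (\ref{goal}) is $G_\emptyset(0)+O(\rho^{\eta K})$. Also $M(\emptyset)\le C_\sigma\rho^{s-\sigma}$, by the definition of $s$.

\medskip
\noindent\emph{Step 2. A majorant, and a probability measure on the leaves.}
Put $U(l)=\|G_l\|$ for a leaf. For the other vertices define recursively
$$V(w)=\sum_aU(wa),\qquad U(w)=\max\{\|G_w\|,\tfrac12V(w)\}.$$
For words which are not vertices we set $G=0$ and $U=0$. Thus $\|G_w\|\le U(w)$, and $U(w)\le V(w)\le2U(w)$ at every vertex which is not a leaf.

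For $\zeta\in\K$ let $G_w^\zeta=\sum T_{\zeta c(w,u)}G_{wu}$, the sum being over the leaves $wu$. We claim that
\begin{equation}\label{shear}
\|G_w^\zeta-G_w\|\le C_1|\zeta|\,U(w)\qquad\text{for }|\zeta|\le1/K .
\end{equation}
At a leaf the left side vanishes. At other vertices,
$$G_w^\zeta=\sum_aT_{\zeta c(w,a)}G_{wa}^{\theta(w,a)\zeta},$$
and these translations have norm less than 3. By induction the left side of (\ref{shear}) is at most $(\frac3{15}C_1+C)|\zeta|V(w)$. This is at most $C_1|\zeta|U(w)$ if $C_1$ is large.

It suffices to prove that $U(\emptyset)<\rho^{s+\sigma}$. Suppose, on the contrary, that
$$U(\emptyset)\ge\rho^{s+\sigma}.$$
Descend the tree at random, with transition probabilities $\PP(a|w)=U(wa)/V(w)$. Let $l$ be the leaf reached, and $w_t$ its prefix of length $t$. Put $L(w)=\log(V(w)/U(w))\in[0,\log2]$. Then
\begin{equation}\label{path}
\PP(u|w)=\frac{U(wu)}{U(w)}\exp\Big(-\sum_{0\le j<|u|}L(wu_1\dots u_j)\Big).
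\end{equation}
Therefore $\EE\exp\sum_tL(w_t)=\sum_lU(l)/U(\emptyset)\le C_\sigma\rho^{-2\sigma}$. By Jensen's inequality,
\begin{equation}\label{loss}
\EE\sum_tL(w_t)\le3\sigma N .
\end{equation}
Since $U(l)\le Cp_l$, formula (\ref{path}) also gives
\begin{equation}\label{free}
\PP(l)\le Cp_l\,\rho^{-s-\sigma}\le CJ_l\,\rho^{-2d\eta-\sigma}.
\end{equation}
Together with (\ref{fat}), this shows that the entropy of $l$ satisfies $H(l)\ge\kappa_1N$, with $\kappa_1>0$ independent of the small numbers $\eta$ and $\sigma$.

\medskip
\noindent\emph{Step 3. Most vertices are good.}
A vertex is \emph{early} if all its prefixes $v$, including itself, satisfy $\lambda_v\ge\rho^{1-3\eta}$. For small $\rho$, an early vertex has no leaf within $n$ generations. An early vertex $w$ with $U(w)>0$ is \emph{good} if the following three conditions hold, and \emph{bad} otherwise. In them, $u$ runs over the words of length $n$.
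\begin{itemize}
\item[(a)] $\sum_uU(wu)\le(1+\delta^2)U(w)$.
\item[(b)] $M(w)\le\rho^{-\eta/2}U(w)$ and $p_w\le\rho^{-d-2}U(w)$.
\item[(c)] $\PP\big(\operatorname{dist}(c(w,u),E)>\vp_0\,\big|\,w\big)>\vp_0$ for every hyperplane $E$.
\end{itemize}
We claim that
\begin{equation}\label{bad}
\EE\,\#\{t:\ w_t\text{ is bad}\}\le C\vp N,
\end{equation}
where $C$ depends only on the system and on $\kappa$.

For (a), note that by (\ref{path}) the ratio $\sum_uU(wu)/U(w)$ is the conditional mean of $e^X$, where $X$ is the sum of the next $n$ values of $L$. We have $e^X-1\le2^nX$. So by (\ref{loss}) the expected number of failures is at most $3n2^n\delta^{-2}\sigma N$. This is less than $\vp N$ for small $\sigma$.

For (b), use $\PP(w)\le U(w)/U(\emptyset)$. At each depth $t$, the means of $M(w_t)/U(w_t)$ and $p_{w_t}/U(w_t)$ are then at most $C_\sigma\rho^{-2\sigma}$ and $\rho^{-d-1}$. By Markov's inequality the expected number of failures is $o(N)$.

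For (c), take $n_0$ large, and consider for each $v\in\A^{n_0}$ the set
$$I_v=\{(W',y,E):\ v\in\mathcal U_{n_0}(W',y,E)\}.$$
These are finitely many compact sets; for a family, we include the system among the coordinates. Hence any of them which come close enough to one point have a common point. So if $\vp_0<\frac12$ is small and $n\ge n_0$ is large, (\ref{slope}) has the following consequence. When (c) fails at $w$, the word $v$ formed by the next $n_0$ letters lies in a single set $\mathcal U_{n_0}(W',y,E)$ with conditional probability at least $\frac12$.

By Jensen's inequality and (\ref{frost}), at every early vertex
$$\EE\Big[\log\frac{J_v}{\PP(v|w)}\,\Big|\,w\Big]\le\vp n_0 .$$
When (c) fails, we apply Jensen's inequality separately on $\mathcal U_{n_0}(W',y,E)$ and on its complement. The bound improves to
$$\log2+\tfrac12\log Z_{n_0}(s)+\vp n_0\le-\kappa n_0/3 .$$
Now fix $j$ modulo $n_0$, and cut $l$ at the early times $t\equiv j$. By (B), $J_l$ is at most the product of the weights $J$ of the pieces. The initial and final pieces contribute at most $C\eta N+O(1)$ to $\EE\log(J_l/\PP(l))$. Let $B_j$ be the expected number of failures of (c) at early times $t\equiv j$. Then (\ref{free}) gives
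$$-(2d\eta+\sigma)N-O(1)\le\EE\log\frac{J_l}{\PP(l)}\le C(\vp+\eta)N-\frac{\kappa n_0}3B_j+O(1).$$
Summing over $j$ completes the proof of (\ref{bad}).

\medskip
\noindent\emph{Step 4. Two good vertices with nearby preimages.}
Divide the leaves into at most $CN\rho^{-4d\eta}$ \emph{types}, in such a way that two leaves of the same type satisfy
\begin{equation}\label{type}
|l|=|l'|,\qquad|y_l-y_{l'}|\le\rho^{2\eta},\qquad|D_{l'}/D_l-1|\le\rho^{2\eta}.
\end{equation}
For small $\eta$ we have $H(l\,|\,\text{type})\ge\frac34\kappa_1N$.

Let $i\le|l|$ be a multiple of $n_1$. Let $l'$ be a conditionally independent copy of $l$, given the type and the letters after position $i$. Write $w'_t$ for its prefixes. Say that the pair \emph{splits at $i$} if $|q_{w_i}-q_{w_i'}|\ge r_0^{n_1}$.

The point $q_{w_i'}$ lies in $R_v$, where $v$ consists of the last $n_1$ letters of $w'_i$. By (S), if $l$ is known and there is no split, at most $Q$ words $v$ are possible. Therefore the entropy of this block, given the type and the later letters, is at most
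$$\log(2Q)+n_1\log|\A|\cdot\PP(\text{split at }i).$$
We sum over $i$, using the chain rule from the end of the word, and take $n_1$ large. This gives $\sum_i\PP(\text{split at }i)\ge3\kappa_2N$ for some $\kappa_2>0$. Consequently
\begin{equation}\label{split}
\sum_i\PP\big(\text{split at }i,\text{ and }|l|-i\ge\kappa_2N\big)\ge2\kappa_2N .
\end{equation}

Consider such a pair. Let $\zeta_1$ be a small multiple of $1/K$. Let $t>i$ be the first time for which $\lambda_{w_t}b_v\le\zeta_1\rho$, where $v$ is the common subword in positions $i+1,\dots,t$. Such a time exists, and $t<|l|$, because $|l|-i\ge\kappa_2N$ and $\eta$ is small. Write
$$w=w_t,\qquad w'=w'_t,\qquad l=we,\qquad l'=w'e .$$
Since $\lambda_l\asymp\lambda_{l'}$, we have
\begin{equation}\label{match}
\lambda_wb_v\asymp\lambda_{w'}b_v\asymp\zeta_1\rho ,
\end{equation}
with constants depending only on the system. Thus $b_v\asymp\zeta_1\rho^{2\eta}\lambda_e$, while $|v|+|e|\ge\kappa_2N$. For small $\eta$ it follows that both $|v|$ and $|e|$ are at least a fixed multiple of $N$. So there is $\beta>0$, independent of $\eta$, such that
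\begin{equation}\label{beta}
r:=\rho/\lambda_w\le\rho^\beta,\qquad\|W_w-W_{w'}\|_{C^1}\le\rho^\beta,\qquad 15^{-|u|}\le\rho^\beta\ \text{ for all leaves }wu .
\end{equation}
In particular $w$ and $w'$ are early.

For a given leaf and a given time $t$, at most $C_*$ values of $i$ can satisfy (\ref{match}), because $b_v$ decreases geometrically with $|v|$. Also, $l'$ has the same law as $l$. Hence, by (\ref{bad}), the pairs for which $w$ or $w'$ is bad contribute at most $2C_*C\vp N$ to (\ref{split}). We choose $\vp$ so that this is less than $\kappa_2N$. Then there is a pair as above for which \emph{both $w$ and $w'$ are good}, and we fix it. From now on constants may depend on $K$, but not on $\delta$, $n$ or $\sigma$.

\medskip
\noindent\emph{Step 5. Comparison of the two subtrees.}
Let $W_w$ and $W_{w'}$ be the graphs of $\psi$ and $\tilde\psi$, and put $\Delta=\tilde\psi(y_w)-\psi(y_w)$.

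The horizontal curve $\gamma=f_e((\D\times\{y_l\})\cap R_e)$ passes through $q_w$. By (\ref{type}) it meets $W_{w'}$ within $C\lambda_e\rho^{2\eta}\le Cr$ of $q_{w'}$. The map $f_v$ sends its two intersections with $W_w$ and $W_{w'}$ to $q_{w_i}$ and to a point within $o(1)$ of $q_{w'_i}$. Since the pair splits at $i$, (B) gives $|\Delta|\asymp b_v\asymp r$. It also follows that $|y_w-y_{w'}|\le Cr$. Put
$$\zeta=D_w\Delta/\rho,\qquad\tau_*=D_w(y_w-y_{w'})/\rho .$$
Then $|\tau_*|\le C$, and $C^{-1}\le|\zeta|\le1/K$ by the choice of $\zeta_1$.

We have $D_l=D_w\cdot(\varphi_e^{W_w})'(y_l)$, and likewise for $l'$. So (B), (\ref{type}) and (\ref{beta}) give $D_{w'}=D_w(1+O(\rho^{2\eta}))$.

Let $\ba$ be such that $w\ba$ or $w'\ba$ is near. Put $y=\pi_{W_w}(\ba)$ and $y'=\pi_{W_{w'}}(\ba)$. Both lie within $Cr\rho^{-\eta}$ of $y_w$, and in this range $\tilde\psi-\psi=\Delta+O(r\rho^{\beta-\eta})$. By the definition of the slope,
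$$y'=y+c_{W_w}(\ba)\,\Delta+O(r\rho^{\beta-\eta}).$$
We now linearize $\varphi_w^W$ at $y_w$ and $\varphi_{w'}^W$ at $y_{w'}$. Since $\beta\ge4\eta$, we obtain
\begin{equation}\label{comp}
\frac{\pi(w'\ba)-y_0}\rho=\frac{\pi(w\ba)-y_0}\rho+\tau_*+\zeta\,c_{W_w}(\ba)+O(\rho^\eta).
\end{equation}

Suppose that both sequences are near. By (\ref{slope}) and (\ref{beta}) we may replace $c_{W_w}(\ba)$ in (\ref{comp}) by $c(w,u)$, where $wu$ is the leaf at the beginning of $w\ba$. For all other $\ba$, both quotients in (\ref{comp}) exceed $\frac12\rho^{-\eta}$ in modulus. The corresponding translates of $g$ then have norm $O(\rho^{\eta K})$.

The tail $\ba$ has law $m$ after either word. So we may integrate, and group the tails by their first $n$ letters. With $\tau_u=\tau_*+\zeta c(w,u)$ we get
$$\sum_{|u|=n}\Big\|\frac{p_w}{p_{w'}}G_{w'u}-T_{\tau_u}G_{wu}^{\theta(w,u)\zeta}\Big\|\le C\big(\rho^\eta M(w)+\rho^{\eta K}p_w\big).$$
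If $wu$ is not a vertex, the second term inside the norm is zero, and we set $\tau_u=0$. By (b), the right side is $o(U(w))$. Now use (\ref{shear}) and (a), and take $15^{-n}\le\delta$. This yields
\begin{equation}\label{comp2}
\sum_{|u|=n}\Big\|\frac{p_w}{p_{w'}}G_{w'u}-T_{\tau_u}G_{wu}\Big\|\le C\delta\,U(w).
\end{equation}

\medskip
\noindent\emph{Step 6. The contradiction.}
By (a), $V(w)<2U(w)$, so $U(w)=\|G_w\|$. Put $G=G_w/\|G_w\|$. Since $G_w=\sum_uG_{wu}$ and $\|G_{wu}\|\le U(wu)$, expanding the square gives
$$\sum_uU(wu)\Big\|\frac{G_{wu}}{U(wu)}-G\Big\|^2\le2\sum_uU(wu)-2U(w)\le2\delta^2U(w).$$
By the Cauchy--Schwarz inequality,
$$\sum_u\|G_{wu}-U(wu)G\|\le2\delta\,U(w).$$
The same holds for $w'$, with $G'=G_{w'}/\|G_{w'}\|$. By (\ref{comp2}) we also have $\frac{p_w}{p_{w'}}U(w')\le CU(w)$. Inserting these estimates in (\ref{comp2}), we find real numbers $r_u$ such that
$$\sum_u\frac{U(wu)}{U(w)}\,\|T_{\tau_u}G-r_uG'\|\le C\delta .$$
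By (\ref{path}), $\PP(u|w)\le U(wu)/U(w)$. So outside a set of words of conditional probability at most $\vp_0/2$, we have
\begin{equation}\label{last}
\|T_{\tau_u}G-r_uG'\|\le C\delta/\vp_0 .
\end{equation}
For small $\delta$ this forces $|r_u|\asymp1$.

Using (c), choose successively words $u^0,\dots,u^d$ which satisfy (\ref{last}), in such a way that each slope $c(w,u^j)$ is at distance more than $\vp_0$ from a hyperplane through the preceding ones. The vectors
$$\Delta_j=\zeta\,\big(c(w,u^j)-c(w,u^0)\big),\qquad 1\le j\le d,$$
satisfy the hypothesis of Lemma \ref{band}, with $\vp_1$ independent of $\delta$ and $n$. But by (\ref{last}), each $T_{\Delta_j}G$ is within $C\delta/\vp_0$ of a real multiple of $G$. For small $\delta$ this contradicts $\|G\|=1$, and (\ref{goal}) is proved.
\end{proof}

\section{Dependence of the unstable direction on the prehistory}

Let $\Sigma$ be the space of pairs $(\ba,\bx)$ of sequences, the past and the future. The backward shift is $S(\ba,\bx)=(a_2a_3\dots,\ a_1x_1x_2\dots)$. Put $W_\bx=\lim_n W_{x_n\dots x_1}$, and
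$$q=\gamma_\ba\cap W_\bx,\qquad c=c_{W_\bx}(\ba).$$
Then $q\circ S=f_{a_1}^{-1}(q)$. For $0\le k\le\infty$, let $j_k$ consist of $q$ and the first $k$ derivatives of $\gamma_\ba$ at $q$.

For an $S$-invariant probability $\nu$, let $h$ be its entropy. Let $\chi$ and $\chi_u$ be the mean exponential rates of decrease of $\lambda_{a_1\dots a_n}$ and $b_{a_1\dots a_n}$. Put
$$F_k=H(a_1\,|\,\bx,j_k),\qquad F=F_0 .$$
The number $F$ is a folding entropy, and $F_k$ decreases to $F_\infty$. The data $(a_1,\bx,j_k)$ and $(\bx,j_k)\circ S$ determine each other. Hence
\begin{equation}\label{chain}
H(a_1\dots a_n\,|\,\bx,j_k)=nF_k .
\end{equation}
Combining this for $k=0$ with (\ref{frost}) and Jensen's inequality, we get
\begin{equation}\label{var}
F+\int\log p_{a_1}\,d\nu+s\chi\le0 .
\end{equation}

\begin{pro}\label{jets}
Suppose that the branches are $C^\infty$ and that $\nu$ is ergodic. Then $F\ge h-d\chi$. If the slope $c$ is almost everywhere a function of $(\bx,q)$, then $F=F_\infty$.
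\end{pro}

\begin{proof}
We may assume that $h>0$. Put $r=e^{-n}$, and write $[Y]_r$ for the cell containing $Y$ in a grid of mesh $r$. Let $A$ consist of the first $\lfloor n/\chi\rfloor$ letters of $\ba$, and $X$ of the first $\lfloor n/\chi_u\rfloor$ letters of $\bx$. Events of probability $o(1)$ change the entropies below by $o(n)$, and will be ignored. We use four estimates:
\begin{align}
H([j_k]_r\,|\,A,X)&=o(n),\label{e1}\\
H(X\,|\,[j_0]_r)&=o(n),\label{e2}\\
H(A\,|\,X,[j_0]_r)&\le nF/\chi+o(n),\label{e3}\\
H(a_1\dots a_t\,|\,\bx,[j_k]_r)&\le tF_k+o(n).\label{e4}
\end{align}
Here $k$ is finite, and in (\ref{e4}) $t$ is at most a small multiple of $n$, depending on $k$.

By the ergodic theorem and (B), the pair $(A,X)$ determines $\gamma_\ba$ and $W_\bx$ up to $re^{o(n)}$. By interpolation the same accuracy holds for $\gamma_\ba$ in $C^k$. This gives (\ref{e1}).

For (\ref{e2}), cut $X$ into blocks of a fixed large length, and discard the last $\vp n$ letters. Given the earlier blocks, $[j_0]_r$ determines the corresponding forward image of $q$ up to $o(1)$. By (S) this leaves at most $Q$ choices for the next block.

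For (\ref{e3}), let $i\le(1-\vp)n/\chi$. The data $X$, $[j_0]_r$ and $a_1\dots a_i$ determine $(\bx,q)\circ S^i$ up to $o(1)$. Approximating $(\bx,q)$ by finite partitions with null boundary, we see that the conditional entropy of $a_{i+1}$ is at most $F+o(1)$. Now sum over $i$. The proof of (\ref{e4}) is the same, since the inverse branches act on bounded sets of horizontal $k$-jets by Lipschitz maps.

Since $H([j_0]_r|X)\le dn+o(n)$, estimate (\ref{e3}) gives
$$nh/\chi-O(1)\le H(A|X)\le dn+nF/\chi+o(n).$$
This is the first assertion.

Suppose now that $c$ is a function of $(\bx,q)$, so that $F_1=F$. We show that $F_k=F$, with $k\ge1$, implies $F_{k+1}=F$. By (\ref{chain}), $H(A,X|[j_k]_r)\ge nF/\chi-O(1)$. With (\ref{e1}), (\ref{e2}) and (\ref{e3}) this gives
\begin{equation}\label{e5}
H([j_k]_r\,|\,[j_0]_r)=H(A,X\,|\,[j_0]_r)-H(A,X\,|\,[j_k]_r)+o(n)=o(n).
\end{equation}

Let $X_0$ consist of the first $\lfloor\frac35n/\chi_u\rfloor$ letters of $\bx$. Let $\bx'$ be a conditionally independent copy of $\bx$, given $(\ba,X_0)$. We use primes for the quantities attached to $(\ba,\bx')$, which again has law $\nu$. Since $h>0$, the conditional laws of the future given the past have no atoms. By (S), the images of $q$ and $q'$ at time $|X_0|$ are therefore at distance at least $e^{-o(n)}$, with probability tending to 1. So with probability tending to 1,
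$$r^{2/3}\le|q-q'|\le r^{1/2}.$$

Within distance $r^{1/2}$ of $q$, the curve $\gamma_\ba$ differs from its tangent line by $O(r)$. Hence $[j_k]_r$ and $X'$ determine $q'$ up to $re^{o(n)}$. By (\ref{e5}) applied to $(\ba,\bx')$, they determine $[j'_k]_r$ up to entropy $o(n)$. The difference quotient of $\gamma_\ba^{(k)}$ between $q$ and $q'$ then gives $\gamma_\ba^{(k+1)}$ at $q$ with error $O(r^{1/3})$. Thus
$$H([j_{k+1}]_{r^{1/3}}\,|\,[j_k]_r,X')=o(n).$$
The extra variable $X'$ carries little information:
$$I(X';\ba,\bx\,|\,X_0)=I(X';\ba\,|\,X_0)=H(X|X_0)-(|X|-|X_0|)h=o(n).$$
So we may replace $X'$ by $X_0$ in the conditioning. Using (\ref{e5}) once more, we get
$$H([j_{k+1}]_{r^{1/3}}\,|\,\bx,j_0)=o(n).$$
Let $t$ be the integer part of a small multiple of $n$. By (\ref{chain}) and (\ref{e4}),
$$tF=H(a_1\dots a_t\,|\,\bx,j_0)\le H(a_1\dots a_t\,|\,\bx,[j_{k+1}]_{r^{1/3}})+o(n)\le tF_{k+1}+o(n).$$
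Hence $F_{k+1}=F$. By induction, $F_\infty=F$.
\end{proof}

\begin{defn}
An invariant measure $\nu$ is \emph{flat} if the conditional law of $c$ given $(\bx,q)$ is almost surely carried by a hyperplane.
\end{defn}

To a word $u$ of length $n$ we attach the \emph{empirical measure} $\frac1n\sum_{t<n}\delta_{S^t(u\ba,\bx)}$. The choice of $\ba$ and $\bx$ does not affect limits as $n\to\infty$.

\begin{lem}\label{limit}
Along a sequence $n\to\infty$, let $P_n$ be probability measures on sets $\mathcal U_n(W^n,y^n,E^n)$. Suppose that the $P_n$-averages of the empirical measures converge to $\nu$. Then $\limsup\frac1nH(P_n)\le F(\nu)$, and equality implies that $\nu$ is flat.
\end{lem}

\begin{proof}
Fix $\bx$, and for each $u$ choose the tail $\ba$ given by the definition of $\mathcal U_n$. Pull back $y^n$ and $E^n$ along $u_1\dots u_t$, to a point $y_t$ and a hyperplane $E_t$. These depend only on $u_1\dots u_t$, and $E_t$ meets $\D$. Average the point masses at $(S^t(u\ba,\bx),y_t,E_t)$ over $t$ and $P_n$, and let $\tilde\nu$ be a limit along a subsequence realizing the $\limsup$.

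The measure $\tilde\nu$ projects to $\nu$ and is invariant under the lifted shift. Almost surely, $y$ is the coordinate of $q$, and $c\in E$. Conditional entropy with respect to a continuous factor is concave and upper semicontinuous. So the chain rule gives
$$\limsup\tfrac1nH(P_n)\le H_{\tilde\nu}(a_1\,|\,\bx,q,E)\le F(\nu).$$
Suppose that equality holds. As in (\ref{chain}), we get
$$H(a_1\dots a_k\,|\,\bx,q,E)=kF=H(a_1\dots a_k\,|\,\bx,q)\quad\text{for all }k.$$
Thus $\ba$ and $E$ are conditionally independent given $(\bx,q)$. Since $c\in E$ almost surely, $\nu$ is flat.
\end{proof}

\begin{pro}\label{expose}
Suppose that the Bernoulli measure $\nu$ on $\Sigma$ with weights $p_a$ is not flat. Then some power of the system, with suitable positive weights, satisfies $Z_1(s)<1$, where $s$ is the exponent for these new weights.
\end{pro}

\begin{proof}
Choose sets $\mathcal T_n\subset\A^n$ with $\sum_{u\in\mathcal T_n}p_u\to1$, whose empirical measures converge uniformly to $\nu$. On $\mathcal T_n$ we have $p_u=e^{-nh+o(n)}$ and $\lambda_u=e^{-n\chi+o(n)}$. Apply Lemma \ref{limit} to uniform distributions. It gives $\vp>0$ such that, for all large $n$ and all $W,y,E$,
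$$\#\big(\mathcal T_n\cap\mathcal U_n(W,y,E)\big)\le e^{n(F-\vp)}.$$

Fix $B$ with $\lambda_u^{-d}\le e^{(B-1)|u|}$ for all $u$. Give the $n$-th power the weights $p'_u$, proportional to $p_u$ on $\mathcal T_n$ and to $e^{-Bn}p_u$ elsewhere. The normalizing factor tends to 1. Let $s=s_n$ be the corresponding exponent. Apply (\ref{var}) to the new system and the old measure $\nu$:
$$nF-nh-Bn\sum_{u\notin\mathcal T_n}p_u+sn\chi\le o(1).$$
So $s\chi\le h-F+o(1)$. Each $u\in\mathcal T_n$ therefore has $p'_u\lambda_u^{-s}\le e^{-nF+o(n)}$, and the words of $\mathcal T_n$ contribute at most $e^{-\vp n+o(n)}$ to $Z_1(s)$. The other words contribute at most $2e^{-n}$.
\end{proof}

\section{Interior of the stable slices in the holomorphic case}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{A horseshoe.} Let $q_*$ be the periodic point in (i). For the construction of the horseshoe, replace $f$ by the iterate given by the period of $q_*$, and $\Lambda$ by the mixing piece of its spectral decomposition which contains $q_*$. Both hypotheses are preserved. Take a holomorphic chart at $q_*$ whose axes are the two eigendirections, and let $R$ be a small bidisc in it, rescaled to unit size.

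We use the usual construction of horseshoes with nearly full pressure. Given $\vp>0$, the specification property of $\hat\Lambda$ provides $\vp'>0$ and, for all large $n$, an $(n,\vp')$-separated set $\A$ of fixed points of $f^n$ with the following properties. The set $\A$ contains $q_*$. The periodic prehistories of its points are as close as we wish to that of $q_*$. Finally,
$$\sum_{a\in\A}|Df^n|_{E^s_a}|^2\ge e^{n(P(2\phi^s)-\vp)} .$$
We take the diameter of $R$ much smaller than $\vp'$. Let $f_a$ be the restriction of $f^n$ to the points of $R$ which shadow the orbit of $a$ and return to $R$ at time $n$.

For large $n$, hyperbolicity makes $(f_a)$ a system with disjoint sets $R_a$, and this persists when $f$ is perturbed. By local maximality all the points $q(\ba,\bx)$ lie in $\Lambda$, and the curves $\gamma_\ba$ are local unstable manifolds. We choose $n$ so that the ratio of the multipliers of $f^n$ at $q_*$ is still not real.

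Let $\nu$ be the Bernoulli measure with weights proportional to $\lambda_a^2$. By (B), $h-2\chi\ge\log\sum_a\lambda_a^2$. Moreover $\lambda_a\asymp|Df^n|_{E^s_a}|$, with constants independent of $n$. Different letters $a_1$ give different $n$-th preimages of $q$, and $j_\infty$ determines the germ of $\gamma_\ba$. So $F_\infty\le\log\omega_n$. By (ii) and Proposition \ref{jets}, for small $\vp$ and large $n$ we have
$$F\ge h-2\chi>\log\omega_n\ge F_\infty .$$
By the same proposition, $c$ is not almost everywhere a function of $(\bx,q)$.

\smallskip
\emph{The measure $\nu$ is not flat.} Let $\kappa_\xi$ be the conditional law of $c$ given $(\bx,q)$, at the point $\xi=(\ba,\bx)$. Let $\Phi_\xi$ be the action of $Df_{a_1}$ on slopes at $q(S\xi)$, and let $\theta(\xi)$ be its linear part. The measure $(\Phi_\xi)_*\kappa_{S\xi}$ is obtained from $\kappa_\xi$ by conditioning further on $a_1$. So it is absolutely continuous with respect to $\kappa_\xi$.

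It follows that the set where $\kappa_\xi$ is a Dirac mass is forward invariant under $S$, modulo null sets. It does not have full measure, so by ergodicity it is null. If $\nu$ were flat, $\kappa_\xi$ would therefore lie on a unique line $E_\xi$, and we would have $E_\xi=\Phi_\xi(E_{S\xi})$. The directions of these lines would exhibit $(\theta/|\theta|)^2$ as a measurable coboundary.

We now use the measurable Liv\v sic theorem \cite{PP}: if a H\"older function from a full shift to the circle is a measurable coboundary for a fully supported Bernoulli measure, then it is a continuous coboundary. Thus $\theta$ would be real at every fixed point of $S$. At the fixed point which codes $q_*$, however, $\theta$ is the ratio of the multipliers of $f^n$. This contradiction shows that $\nu$ is not flat.

\smallskip
\emph{Densities.} By Proposition \ref{expose} and Theorem \ref{dens}, some power of the system, with suitable weights, has $s=2$ and $Z_1(2)<1$. The last inequality is an open condition. Indeed, the numbers $\lambda_u$ vary continuously with the system, and the compact sets $\{(W,y,E):u\in\mathcal U_1(W,y,E)\}$ vary upper semicontinuously.

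So $Z_1(2)<1$ for the compact family of systems defined by the holomorphic maps $\tilde f$ in a small closed neighbourhood of $f$. The exponent $s$ of this family is at most 2, so Theorem \ref{dens} applies to it. All the measures $\mu_W$, for all these maps, thus have uniformly H\"older densities. The measures depend weakly continuously on $(\tilde f,W)$. Hence the densities depend continuously on $(\tilde f,W)$ in the uniform norm.

Choose $y_*$ at which the density for $f$ and $W=\{0\}\times\D$ is positive. For $\tilde f$ near $f$ and $(z,y)$ near $(0,y_*)$, the density for $\tilde f$ and $W=\{z\}\times\D$ is positive at $y$. So $(z,y)$ lies on one of the curves $\gamma_\ba$ of $\tilde f$. This proves that $\Lambda$ is a blender.

\smallskip
\emph{All slices.} Return to the original map and the whole basic set. Let $q\in\Lambda$ and $r'>0$. By transitivity and the local product structure, there are arbitrarily large $k$ and points $q'\in\Lambda$, as close as we wish to $q_*$, with $f^k(q')\in W^s_{r'}(q)$. The local stable manifold of $q'$ contains a curve $W\in\mathcal V$. Each point $W\cap\gamma_\ba$ has a full orbit which stays close to $\Lambda$, so it belongs to $\Lambda$. These points form the support of a measure with continuous density on $W$, hence $W\cap\Lambda$ has interior in $W$.

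For large $k$, the map $f^k$ sends $W$ into $W^s_{2r'}(q)$ and is open there. So the slice has interior points arbitrarily close to $q$. This applies to every point of every slice. The same argument works for the continuation of $\Lambda$ under $\tilde f$.
\end{proof}

The hypotheses can be checked by hand for a quadratic family.

\begin{cor}
Let $\lambda\in\mathbb C\setminus\mathbb R$ with $|\lambda|<1$, and let $\vp\ne0$ be small enough in terms of $\lambda$. Let $\Lambda$ be the saddle basic set near $\{|z|=1,\ w=0\}$ of the endomorphism of $\mathbb P^2$ given by
$$f(z,w)=(z^2,\ w^2+\lambda w+\vp z).$$
If $|\lambda|>1/\sqrt2$, then every stable slice of $\Lambda$ has dense interior, and $\Lambda$ is a blender. If $|\lambda|<1/\sqrt2$, every stable slice has dimension less than $2$.
\end{cor}

\begin{proof}
For $|z|\le2$, the map $w\mapsto w^2+\lambda w+\vp z$ contracts a disc $|w|\le C|\vp|$ into itself. So $\hat\Lambda$ is the solenoid of $z^2$, and
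$$P(2\phi^s)=\log2+2\log|\lambda|+O(\vp).$$
The second assertion follows from \cite{Mi}. The fixed point over $z=1$ has multipliers $2$ and $\lambda+O(\vp)$, so (i) holds. It remains to show that $h_{ov}=0$.

Write $z=e^t$. The backward orbits of $z$ are $z_{-n}=\exp(2^{-n}(t+2\pi i\alpha))$, indexed by the $2$-adic integers $\alpha$. The corresponding unstable manifolds are graphs $w=\gamma_\alpha(t)$. These functions are holomorphic for $\operatorname{Re}t<\log2$, continuous in $\alpha$, and satisfy $\gamma_\alpha(t+2\pi i)=\gamma_{\alpha+1}(t)$.

Suppose that two different prehistories of a point have the same germ. Pulling back to the last point they share, we get $\gamma_\alpha=\gamma_{\alpha'}$ with $\alpha-\alpha'$ odd. Then $\gamma_{\alpha+k}=\gamma_{\alpha'+k}$ for all integers $k$, and by continuity for all $2$-adic $k$. The multiples of $\alpha-\alpha'$ are dense, so $\gamma_\alpha$ does not depend on $\alpha$. It is therefore a function $\gamma(z)=O(\vp)$ with
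$$\gamma(z^2)=\gamma(z)^2+\lambda\gamma(z)+\vp z .$$
Its Fourier coefficients on the unit circle satisfy $\hat\gamma(k)=\lambda\hat\gamma(2k)+O(\vp^2)$, uniformly in $k$. By iteration, $\hat\gamma(1)=O(\vp^2)$. But comparing the coefficients of $z$ gives $\lambda\hat\gamma(1)=-\vp+O(\vp^2)$. This is impossible for small $\vp\neq0$.
\end{proof}

For $\vp=0$ the set $\Lambda$ is a circle, each slice is a single point, and $h_{ov}=\log2$.

\section{Results in the real case}

Let $f$ now be a $C^\infty$ map of a real surface, and $\Lambda$ a saddle basic set. Define $h_{ov}$ as before, with ``the same germ'' replaced by ``the same infinite jet''.

\begin{thm}\label{real}
If $P(\phi^s)>h_{ov}$, then every stable slice of $\Lambda$ has dense interior in the stable manifold. The same holds for all maps $C^2$-close to $f$, and $\Lambda$ is a blender in the $C^2$ topology.
\end{thm}

\begin{proof}
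Repeat the proof of Theorem \ref{main} with $d=1$, any periodic point $q_*$, and weights proportional to $\lambda_a$. Hyperplanes are now points. So the measure is flat exactly when $c$ is a function of $(\bx,q)$, and Proposition \ref{jets} excludes this directly. The $C^1$-closure of a small $C^2$-neighbourhood of $f$ defines a compact family of systems, and the rest of the proof is unchanged.
\end{proof}

Berger's entropy condition $h_{top}(f|_\Lambda)>\max|\phi^s|$ implies $P(\phi^s)>0$. So, for smooth surface maps, a basic set which satisfies it can fail to be a blender only if exponentially many prehistories of a point have unstable manifolds tangent to infinite order.

For Tsujii's attractors the weights need not be changed, and we obtain the density of the SRB measure itself.

\begin{thm}\label{srb}
Let $T(x,y)=(\ell x,\lambda y+\Psi(x))$ on $\mathbb R/\mathbb Z\times\mathbb R$, where $\ell\ge2$ is an integer, $1/\ell<\lambda<1$ and $\Psi$ is real analytic. Then either the attractor of $T$ is the graph of an analytic function, or the SRB measure of $T$ has a H\"older continuous density.
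\end{thm}

\begin{proof}
The unstable manifolds are the graphs of the analytic almost periodic functions
$$\gamma_\alpha(x)=\sum_{n\ge1}\lambda^{n-1}\Psi\big(\ell^{-n}(x+\alpha)\big),$$
where $\alpha$ is an $\ell$-adic integer. The SRB measure is $\int\delta_x\otimes\mu_x\,dx$, where $\mu_x$ is the law of $\gamma_\alpha(x)$ under Haar measure \cite{Ts}.

We first recall a known dichotomy (compare \cite{RS}, \cite{Re}). For $k$ not divisible by $\ell$, put $\hat\Psi_k=\sum_{j\ge0}\lambda^j\hat\Psi(k\ell^j)$. For $n\ge1$, the Fourier coefficient of $\gamma_\alpha$ at the frequency $k/\ell^n$ is $\lambda^{n-1}\hat\Psi_k\,e^{2\pi ik\alpha/\ell^n}$. If all the $\hat\Psi_k$ vanish, then $\gamma_\alpha$ is periodic and independent of $\alpha$, so the attractor is a graph. Otherwise $\gamma_\alpha=\gamma_{\alpha'}$ implies $k(\alpha-\alpha')=0$ for some $k\neq0$, and hence $\alpha=\alpha'$. We assume this second case.

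The inverse branches of a high iterate $T^k$ over $[-1,2]$ define a system, after a linear rescaling of the coordinates. Condition (S) is clear. Give the branches equal weights. The measures $\mu_x$ are then among the $\mu_W$, and $\lambda_u\asymp\lambda^{k|u|}$. Since different pasts have different germs, every invariant measure has $F_\infty=0$.

Suppose that $Z_n(s)\ge1$ for all $n$. Choose sets $\mathcal U_n$ on which $\sum J_u\ge\frac12$, and let $P_n$ be uniform on them. Then
$$\liminf\tfrac1nH(P_n)\ge k(\log\ell+s\log\lambda)>0 .$$
Let $\nu$ be a limit of the averaged empirical measures. By (\ref{var}), $F(\nu)\le k(\log\ell+s\log\lambda)$. So equality holds in Lemma \ref{limit}. Thus $F(\nu)>0$, and $c$ is $\nu$-almost everywhere a function of $(\bx,q)$.

The ergodic component of a point is determined by $\bx$, so $F(\nu)$ is the average of $F$ over the components. Some component therefore has $F>0=F_\infty$, with $c$ a function of $(\bx,q)$. This contradicts Proposition \ref{jets}.

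Hence Theorem \ref{dens} applies, and the measures $\mu_x$ have uniformly H\"older densities. Moreover $|\gamma_\alpha(x)-\gamma_\alpha(x')|\le C|x-x'|$. So after smoothing at scale $r$, the densities of $\mu_x$ and $\mu_{x'}$ differ by at most $C|x-x'|r^{-2}$. Taking $r=|x-x'|^{1/3}$ gives H\"older continuity in both variables.
\end{proof}

\end{document}
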